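# Symplectic Calabi–Yau four-manifolds with $b_1>0$ are homeomorphic to torus bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed symplectic four-manifold with torsion canonical class and positive first Betti number is homeomorphic to a $T^2$-bundle over $T^2$. No assumption is made on the fundamental group. The main step produces pseudoholomorphic cylinders with at most one handle that sweep out the infinite cyclic covers, including when $b^+>1$.

## 1. Introduction

A closed connected symplectic four-manifold is *Calabi–Yau* if its canonical class is torsion. These are the minimal manifolds of symplectic Kodaira dimension zero. The known examples are the K3 surface, the Enriques surface and the orientable $T^2$-bundles over $T^2$. Whether there are others is a well-known question; see Li [L1] and Donaldson [D2]. Akhmedov and Zhang meet this gap in their study of fundamental groups of small symplectic manifolds [AZ, §§2.3, 2.5].

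The best general result is due to Bauer [Bau] and Li [L2], following Morgan–Szabó [MS]: every example has the Betti numbers of a known one. Friedl and Vidussi [FV] determined the homotopy or homeomorphism type under hypotheses on $\pi_1$, for instance when it is the group of an infrasolvmanifold. Baraglia [Bar] computed the mod 2 Seiberg–Witten invariants of spin structures, which gives further restrictions. Applied to finite covers, these gauge-theoretic results constrain the finite quotients of $\pi_1$. They leave the group itself undetermined.

**Theorem.** *Every symplectic Calabi–Yau four-manifold with $b_1>0$ is homeomorphic to a $T^2$-bundle over $T^2$.*

In particular such a manifold is aspherical with polycyclic fundamental group, and it is homeomorphic to $T^4$ if $b_1=4$. Luttinger surgery preserves minimality, Kodaira dimension and Euler characteristic [HL]. So any sequence of Luttinger surgeries on a $T^2$-bundle over $T^2$ gives a manifold homeomorphic to such a bundle. This settles, topologically, a case singled out in [AZ, §2.5]. We do not determine diffeomorphism types, and we prove nothing about $b_1=0$.

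The guiding principle goes back to Nori [No]: a family of curves that sweeps out a manifold with nonzero degree cannot lift to an infinite cover. When $b^+>1$, Gromov invariants provide no closed curves to use. We work instead on an infinite cyclic cover, where a Borsuk–Ulam argument replaces wall crossing. The passage to curves is a weak form of Taubes's theorem [Ta], based on the integral identities in [D1]. Our use of high powers of the point class $U$ is inspired by Floer-theoretic closing lemmas such as [CPZ].

Section 3 contains the analysis. Section 4 divides the problem into a nilpotent case, treated in §§5–7, and one further case, treated in §8.

## 2. Preliminaries

Let $(X,\omega)$ be as in the Theorem and let $\pi=\pi_1X$. By Bauer and Li, every finite cover has zero Euler characteristic and signature, and $b^+=b_1-1\in\{1,2,3\}$. It suffices to prove:

$$\text{some finite cover of }X\text{ is aspherical with polycyclic fundamental group.}\tag{$*$}$$

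Indeed, the kernel of an epimorphism $\pi\to\mathbb Z^2$ is then an orientable, virtually polycyclic $PD_2$-group, hence $\mathbb Z^2$. So $X$ is homotopy equivalent to a torus bundle over the torus, and homeomorphic to it by [FQ, §11.5].

We may therefore pass to finite covers and perturb $\omega$. **Assume that the canonical bundle is trivial, $[\omega]$ is rational, and $b_1$ is maximal among finite covers.** All further finite covers then induce isomorphisms in rational cohomology. For characters $\phi,\chi\in H^1(X;\mathbb R)$ put $\omega(\phi,\chi)=\int_X\phi\wedge\chi\wedge\omega$.

### 2.1. Group theory

We use three known results.

**(G1)** [BNS, Br] Call a nonzero real character $\chi$ of a finitely generated group *axial* if every action on an $\mathbb R$-tree with translation length function $|\chi|$ has an invariant line. This is an open condition. The kernel of a homomorphism to $\mathbb Z^k$ is finitely generated if and only if all nonzero characters factoring through it are axial.

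**(G2)** [HK] For $n=3,4$, an infinite cyclic cover of a $PD_n$-space of Euler characteristic zero is a $PD_{n-1}$-space if its fundamental group is finitely generated. A $PD_2$-space is homotopy equivalent to a closed surface. The group of a $PD_3$-space is virtually torsion-free, and the space is aspherical if the group has one end; see [Cr] and [Hi, Ch. 2].

**(G3)** [Kr, Ca] Let $N$ be an orientable $PD_3$-group containing $\mathbb Z^2$. Suppose it is neither virtually polycyclic nor a Seifert manifold group. Then $N$ acts on a nontrivial reduced JSJ tree, invariant under automorphisms, with edge groups $\mathbb Z^2$. Every subgroup $\mathbb Z^2$ fixes a vertex.

In this tree, *each nontrivial elliptic element $c$ has bounded fixed set*. To see this, note that its centralizer contains no hyperbolic element. So the edge groups along any finite path fixed by $c$ have a common fixed vertex. But a subgroup $\mathbb Z^2$ cannot fix three consecutive edges: the two middle vertices would be $I$-bundle groups [KR], and $N$ would be virtually polycyclic.

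### 2.2. Infinite cyclic covers

Fix a primitive $\phi\in H^1(X;\mathbb Z)$. Let $X_\infty$ be its cover, $\tau$ the deck transformation, and $X_n=X_\infty/\tau^n$. Choose $h:X_\infty\to\mathbb R$ with $h\tau=h+1$ and with $h^{-1}(0)$ regular and connected. A *slab* is a set $h^{-1}[j,j+1]$. Let $\theta$ be a function of $h$ rising from $0$ to $1$ across one slab.

The Betti numbers of $X_n$ are bounded, so $H_*(X_\infty;\mathbb R)$ is finite-dimensional. A compact cycle is thus homologous to a combination of its distant translates. Hence the intersection form of $X_\infty$ vanishes, and the image $\mathcal F$ of $H_2(X_\infty;\mathbb R)$ in $H_2(X;\mathbb R)=H^2(X;\mathbb R)$ is isotropic. By Milnor's exact sequence [Mi], $\mathcal F^\perp$ consists of the classes of forms

$$\sum_j\eta_j,\qquad \eta_j\text{ the translates of }d\theta\wedge\lambda,\quad\lambda\text{ a closed 1-form on }X_\infty .$$

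It is also isotropic, so $\mathcal F=\mathcal F^\perp$.

Intersecting a locally finite 2-cycle with a level of $h$ gives its *slice* in $H_1(X_\infty)$. Slicing identifies $H_2(X;\mathbb R)/\mathcal F$ with $H_1(X_\infty;\mathbb R)^\tau$, which has dimension $b_1-1$. Let $\Gamma\ne0$ be the slice of $[\omega]$. Up to a sign convention, $\chi(\Gamma)=\omega(\phi,\chi)$.

Let $\Lambda\subset H_1(X_\infty;\mathbb R)^\tau$ be the lattice of slices of integral classes of the $X_n$. Equivalently, it is the image of the $\tau$-periodic integral classes. After scaling $\omega$, we can assume that $\Gamma$ is the slice of an integral class of $X$.

Put $v=\frac12[\omega]^2$. If a cycle $D\subset X_n$ has slice $\Gamma$, then $(D-[\omega])^2=0$, so

$$D^2=2(\omega(D)-nv).\tag{2.1}$$

For any tame almost complex structure on $X_n$, *every irreducible curve has nonnegative square*. By adjunction only a sphere could fail this, and spheres lift to $X_\infty$.

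Fix a compatible $J$ on $X$. A *curve* is a locally finite sum of proper $J$-holomorphic subvarieties with positive integer multiplicities. We use the weak topology of currents. Local area bounds give compactness. Convergence implies local Hausdorff convergence, and it is smooth near smooth points of multiplicity one by Allard's theorem. Let $\mathcal Z$ be the space of curves in $X_\infty$ that are Poincaré dual to $[\omega]$.

## 3. Curves in the infinite cyclic cover

**Definition 3.1.** A compact set $\mathcal K\subset\mathcal Z$ is *negligible* if the following data exist. There is a continuous map $x$ from $\mathcal K$ to a finite graph in $X_\infty$. There are finitely many disjoint compact sets $\mathcal P\subset\mathcal K$, each with a compact connected polyhedron $R\subset X_\infty$. They satisfy:

1. $x(C)\notin C$ unless $C$ belongs to one of the sets $\mathcal P$.
2. On a neighbourhood of $\mathcal P$, the map $x$ is a constant $x_{\mathcal P}\in R$, and only curves of $\mathcal P$ meet $R$.
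3. The projection $\{(C,p)\in\mathcal P\times R:p\in C\}\to R$ has a continuous lift $\ell$ to a covering $\widehat R$. Every point over $x_{\mathcal P}$ is joined by a path to a point over $x_{\mathcal P}$ that is not a value of $\ell$.

**Proposition 3.2.**

*(a) There is a $\tau$-invariant probability measure on $\mathcal Z$ whose mean area in $h^{-1}[0,1)$ is at most $v$.*

*(b) A negligible set has an open neighbourhood $\mathcal O$ with the following property. For every $L\geq1$ there is a $\tau^L$-invariant probability measure on $\mathcal Z$, vanishing on $\mathcal O$, whose mean area in $h^{-1}[0,L)$ is at most $Lv+1$.*

*Proof.* There is a line bundle $E$ on $X$ whose pullback has a connection $A_0$ with $\frac i{2\pi}F_{A_0}=\omega$. For a connection $A$ write $T=\frac i{2\pi}F_A$ and $F^\omega=\langle F_A,\omega\rangle$. The Seiberg–Witten equations for $\Phi=(\alpha,\beta)\in\Omega^0(E)\oplus\Omega^{0,2}(E)$, with parameter $\rho$, are

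$$\bar\partial_A\alpha+\bar\partial_A^*\beta=0,\qquad iF^\omega=\rho-|\alpha|^2+|\beta|^2,\qquad F^{0,2}=\bar\alpha\beta.\tag{3.1}$$

Write them as $D_A\Phi=0$ and $T^+=q_\rho(\Phi)$.

**Step 1: solving for the connection.** If $G=da$, then $\int d\theta\wedge a\wedge G$ does not depend on the choice of primitive on the slab. So it is bounded by a constant times the squared $L^2$ norm of $G$ there. Take a weight $w$ comparable to $e^{-\delta|h-s|}$ and built from translates of $\theta$. For exact $G\in L^2$ we obtain

$$\Big|\int wG\wedge G\Big|\le c\,\delta\int w|G|^2,\qquad\text{hence}\qquad\int w|G|^2\le 4\int w|G^+|^2\tag{3.2}$$

for small $\delta$.

The map $G\mapsto\sqrt2\,G^+$ is an isometry on the $L^2$ closure of $d\Omega^1_c$. A self-dual $L^2$ form orthogonal to its image is closed. The translates of its cohomology class tend to zero in both directions, so it is exact by finite-dimensionality. It then vanishes by the first inequality in (3.2). Thus each compactly supported self-dual form is $G^+$ for a unique exact $G\in L^2$. By (3.2), a uniform bound on $G^+$ gives uniform local $L^2$ bounds on $G$, and hence local $L^p$ bounds.

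**Step 2: a large family of solutions.** Fix $r\gg0$, then $n\gg0$ and $0\le k\le2n$. Let $W=h^{-1}[0,n]$. In this step, "bounded" and $O(1)$ allow dependence on $r$ but not on $n$ or $k$.

Let $\zeta$ be a cutoff that vanishes near $\partial W$ and equals $1$ outside fixed collars. For $\Phi\in L^2_3(W)$, Step 1 determines $T=\omega+G$ and $\rho\in\mathbb R$ by

$$T^+=(1-\zeta)\omega+\zeta q_\rho(\Phi),\qquad\int_WT\wedge\omega=nv+k.$$

Choose a primitive of $G$ linearly, to obtain a connection $A=A(\Phi)$. We can arrange that on the collars $A=A_*+i\xi+a$. Here $A_*$ is fixed up to translation, $\xi$ lies in a fixed space of closed forms representing $H^1(\partial W;\mathbb R)$, and $a$ is controlled by $G$ on the collars. Set

$$\Omega=\{\Phi:\ |\rho|<r,\ \ \sup_W|\Phi|^2<r+c_0\}.$$

This is an $S^1$-invariant neighbourhood of $0$. On $\overline\Omega$, the form $a$ is bounded in $L^p_1$, and $\xi$ is bounded modulo gauge transformations. Also $\int_WG\wedge G=O(1)$ by Stokes' theorem, so $\frac12\int_WT\wedge T=k+O(1)$.

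Let $D_\xi$ be the boundary Dirac operator of $A_*+i\xi$. Let $H_\xi^+$ be its positive spectral subspace in the trace space $H$. Impose the Atiyah–Patodi–Singer condition that the component of $\Phi|_{\partial W}$ in $H^+_\xi$ vanish. The signature and canonical class of $X$ vanish, and the boundary data are precompact modulo gauge. So the linear problem has index $k+O(1)$ [APS].

This boundary condition jumps with $\xi$, and we repair that as follows. Let $\Xi$ be the set of values of $\xi$ on $\overline\Omega$; for fixed $n$ it is relatively compact. A sufficiently negative spectral subspace of $D_0$ meets every $H^+_\xi$, $\xi\in\Xi$, trivially. Enlarge it to a subspace $H'$ that is maximal with this property. Then $H=\bigcup_{\xi\in\Xi}(H'+H_\xi^+)$.

Locally in $\xi$, the spaces $H^+_\xi$ lie with bounded codimension in a smooth family of spectral subspaces. The parameter $\xi$ has bounded dimension. By the Sard–Smale theorem, some $H'+H_\xi^+$ therefore has bounded codimension in $H$.

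Take a smooth function $\varphi$ that is zero on $(-\infty,0]$, positive elsewhere, and eventually $1$. The operators

$$L_\Phi\Psi=\big(D_{A(\Phi)}\Psi,\ \varphi(D_\xi)(\Psi|_{\partial W})\bmod H'\big)$$

form a continuous Fredholm family with compact differences. Their kernels are exactly the solutions of the boundary problem. Evaluating at the parameter just found shows that their common index is $k+O(1)$.

Thus $\Phi\mapsto L_\Phi\Phi$ is an equivariant compact perturbation of a Fredholm operator. By elliptic regularity its zeros in $\overline\Omega$ form a compact set, with bounded local $C^m$ norms modulo gauge, up to the boundary. Let $U$ be the Chern class of the $S^1$ action, in Čech cohomology. The Borsuk–Ulam theorem in the form of [FR] shows that $U^{k-O(1)}\ne0$ on the zeros in $\partial\Omega$ modulo $S^1$.

At a local maximum of $|\Phi|$ where $\zeta=1$, the Weitzenböck formula gives $|\Phi|^2<r+c_0$, if $c_0$ is a large geometric constant. So zeros with $\sup|\Phi|^2=r+c_0$ attain this supremum in the collars. Evaluation on a fine net in the collars maps these zeros equivariantly to $\mathbb C^m\setminus0$, with $m$ bounded. Hence $U^m=0$ there.

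Step 3 shows that there are no zeros with $\rho=-r$. We conclude that

$$U^{k-c(r)}\ne0\ \text{ on the space }\mathcal M\text{ of zeros with }\rho=r\text{, modulo }S^1.\tag{3.3}$$

**Step 3: estimates.** Suppose $\rho=r$. Rescale so that $\Phi=\sqrt r(\alpha,\beta)$, and put $y=1-|\alpha|^2$. Then $iF^\omega=r(y+|\beta|^2)\geq-c_0$.

Let $\langle\cdot\rangle$ denote $1/n$ times the integral over the region $\zeta=1$. Boundary terms tend to zero as $n\to\infty$ with $r$ fixed, and we omit them. Constants $c$ are now independent of $r$. We use the identities

$$\langle|\nabla\alpha|^2\rangle=\langle2|\bar\partial\alpha|^2+iF^\omega|\alpha|^2\rangle,\qquad\bar\partial^2\alpha=F^{0,2}\alpha+O(|\nabla\alpha|).$$

With the Dirac equation, the second gives

$$\langle|\bar\partial\alpha|^2+r|\alpha|^2|\beta|^2\rangle\le c\langle|\beta||\nabla\alpha|\rangle.\tag{3.4}$$

Substituting in the first and absorbing the error gives

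$$\langle|\nabla\alpha|^2+ry^2+r|\beta|^2\rangle\le2\langle iF^\omega\rangle+c/r.\tag{3.5}$$

Inequality (3.5) survives the addition of a fixed bounded form to the curvature equations. Charge conjugation turns a solution with $\rho=-r$ into such a solution with $\rho=r$ and $\langle iF^\omega\rangle\le-2\pi v$. This is impossible for large $r$, which completes the proof of (3.3).

The Weitzenböck formula for $\beta$ gives $2\langle|\bar\partial^*\beta|^2\rangle\geq\langle(ry-c)|\beta|^2\rangle$. With (3.4) and (3.5), this bounds $\langle r^2|\beta|^2\rangle$ and $\langle r|\bar\partial\alpha|^2\rangle$. The equations then bound $\langle r^{-1}|F^+|^2\rangle$, and the value of $\int T\wedge T$ bounds $\langle r^{-1}|F^-|^2\rangle$. Altogether $\langle\mathcal E\rangle\le c$, where

$$\mathcal E=|\nabla\alpha|^2+ry^2+r^2|\beta|^2+r|\bar\partial\alpha|^2+r^{-1}|F|^2+|F^+|.$$

**Step 4: convergence.** Consider solutions with $r\to\infty$, on domains exhausting $X_\infty$, with $\mathcal E$ bounded in $L^1_{\rm loc}$. We have

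$$F=yF+O(|\nabla\alpha|^2)+d(\bar\alpha\nabla\alpha),\tag{3.6}$$

and the first two terms are bounded in $L^1_{\rm loc}$. In Coulomb gauge on a ball, $A$ is therefore bounded in $L^p$ for $1<p<4/3$. It is locally precompact in $L^p$, because $(d^*+d^+)A$ is bounded in $L^1$.

Along a subsequence, $A\to A_\infty$ and $\alpha\to u\in L^p_1$, with $|u|=1$ and $\bar\partial_{A_\infty}u=0$. The form $\bar u\nabla u$ is imaginary and has no $(0,1)$ part, so it vanishes. Thus $A_\infty=-u^{-1}du$, and the limit $T_\infty$ is the normalized distributional Jacobian of a circle-valued map. It has locally finite mass by (3.6), so it is an integral rectifiable cycle [JS].

The $(0,2)$ part of $T_\infty$ lies in $L^2_{\rm loc}$ and is singular with respect to Lebesgue measure, so it is zero. In the same way, $iF^\omega\geq-c_0$ forces its trace to be nonnegative. Its tangent planes are therefore positively oriented complex lines. By [RT], $T_\infty$ is a curve $C\in\mathcal Z$.

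For small $\delta$, define a section $\sigma$ of $E$ as follows. Put $A$ in Coulomb–Neumann gauge on the ball $B_\delta(p)$, and let $\sigma(p)$ be the average of $\alpha$ over the ball in that gauge. This is gauge-equivariant and continuous in all variables. At distance greater than $2\delta$ from $C$, the limit connection is flat and $u$ is parallel. So $|\sigma|\to1$ locally uniformly there.

**Step 5: averaging.** Let $\mathcal K$ be negligible. Choose a compact set $R_*$ containing all the polyhedra $R$ and the graph. For $\delta\ll\epsilon\ll1$, call a solution *close to $\mathcal K$* if:

- $T$ is $\epsilon$-close to $\mathcal K$; and
- $(T,p)$ is $\epsilon$-close to $\{(C,p'):C\in\mathcal K,\ p'\in C\}$ whenever $p\in R_*$ and $\sigma(p)=0$.

We claim that $U$ vanishes on the open set $O$ of such solutions.

Extend $x$ to a neighbourhood of $\mathcal K$, keeping it constant near each $\mathcal P$. Since $E$ is trivial on graphs, $U$ is the Euler class defined by the section $\sigma(x(T))$. By condition 1, it is a sum of classes $U_{\mathcal P}$ supported near the sets $\mathcal P$.

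By condition 2, the zeros of $\sigma$ in $O\times R$ that lie near $\mathcal P$ form an open and closed part of its zero set. This part carries a localized Euler class, whose restriction to $O\times x_{\mathcal P}$ is $U_{\mathcal P}$. The lift $\ell$ extends to a neighbourhood of this part. By excision we obtain a class on $O\times\widehat R$. Its restrictions to $O\times\hat x$, over the lifts $\hat x$ of $x_{\mathcal P}$, add up to $U_{\mathcal P}$. These restrictions are constant along paths, and they vanish when $\hat x$ is not a value of $\ell$. By condition 3 they all vanish. This proves the claim.

Take $k=\lceil n/L\rceil+c(r)$. Consider the translates of a solution by the multiples of $L$ in $[0,n]$, omitting boundedly many near the ends. Each defines an open subset of $\mathcal M$ on which $U=0$. By (3.3) these sets do not cover $\mathcal M$. So there is a solution none of whose translates is close to $\mathcal K$.

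Choose one of its translates uniformly at random. Let $r\to\infty$, with $n=n(r)$ growing fast enough. By Step 3, the joint laws of $T$ and of the integrals of $\mathcal E$ over slabs are tight. By Step 4, a limit law is a $\tau^L$-invariant measure on $\mathcal Z$ that vanishes on a neighbourhood of $\mathcal K$ independent of $L$. Fatou's lemma and $iF^\omega\geq-c_0$ give the area bound. This proves (b). For (a), take $k=c(r)$ and any solution. ∎

## 4. Tori and a nilpotent model

**Closing up.** Take an ergodic $\tau^L$-invariant measure on $\mathcal Z$, with finite mean area $a$ per period. Any given interval contains a level near which the curve is, with positive probability, smooth and transverse on a fixed thin collar. Choose a configuration on this collar, with multiplicities, in the support of its law for the smooth topology.

A typical curve returns very close to this configuration at times $n_1<n_2<\cdots$ in $L\mathbb Z$ of positive density. At each return, splice the curve to the configuration by a cutoff. The part between consecutive returns closes up to a cycle $D_i\subset X_{n_{i+1}-n_i}$ with slice $\Gamma$. This cycle is holomorphic for a tame structure equal to $J$ outside the collar. By (2.1) and the ergodic theorem,

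$$\sum_{i<j}D_i^2=2(a/L-v)n_j+o(n_j).\tag{4.1}$$

**Proposition 4.1.** *Some $X_n$ contains disjoint embedded symplectic tori of square zero, a positive combination $B$ of which has slice $\Gamma$.*

*Proof.* Apply (4.1) to an ergodic component with $a\le v$ of the measure in Proposition 3.2(a). The $D_i^2$ are nonnegative integers, so one is zero; call that cycle $B$. Its components are disjoint, of square zero and of arithmetic genus one. A rational component $Z$ would lie in $\mathcal F$, giving $0=Z\cdot B=\omega(Z)>0$. So all components are embedded tori. ∎

**Proposition 4.2.** *After passing to a finite cover, one of the following holds.*

**(L)** *$b_1=2$, and the cup product on $H^1(X;\mathbb Q)$ is nonzero.*

**(N)** *There is a rational homology equivalence $f:X\to M=Q\backslash\mathbb G$ to a nilmanifold, surjective on $\pi_1$. Its kernel $K$ lies in every finite-index subgroup of $\pi$. For all finite covers, $H_2(X';\mathbb Z)\to H_2(M';\mathbb Z)$ is onto.*

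*Proof.* Suppose (L) fails. Take a symplectic torus $\Sigma$ from Proposition 4.1. Some $\phi\ne0$ vanishes on it, and then $[\Sigma]\in\mathcal F$. Proposition 4.1 for this $\phi$ gives $B\cdot\Sigma=\omega(\Sigma)>0$. So, after a cover, there are tori $\Sigma,\Sigma'$ with nonzero intersection number, meeting transversely in $d$ points.

Let $G$ be a finite quotient of $\pi$, and let $A,A'$ be the images of the two torus groups. The deck group acts trivially on rational homology. Hence every component of the preimage of $\Sigma$ meets every component of the preimage of $\Sigma'$. Counting intersection points gives $|G|\le d|A||A'|$.

A torsion-free nilpotent group of Hirsch length $m$ has quotients of order $p^m$ and exponent $p$ for large primes $p$. So $\pi$ has a maximal torsion-free nilpotent quotient $Q$, of Hirsch length $m\le4$. By the five-term exact sequence, $H^2(Q;\mathbb Q)$ injects in $H^2(X;\mathbb Q)$.

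If $m\le3$, the image is isotropic, so $b_2(Q)\le b_1-1$. This excludes $\mathbb Z^3$ and the Heisenberg lattices, while $Q=\mathbb Z^2$ would give (L). Thus $m=4$ and $b_2(Q)=2b_1-2=b_2(X)$. So $f$ has nonzero degree and is a rational homology equivalence.

For $\pi'$ of finite index, $[K:K\cap\pi']$ divides $\deg f$. Pass to a subgroup maximizing this index. Then $K$ lies in every finite-index subgroup. The group $\pi/[K,\pi]$ is nilpotent, hence residually finite, so $K=[K,\pi]$. The five-term sequence gives surjectivity on $H_2$. The same argument applies to every finite cover. ∎

In case (N), the Lie algebra of $\mathbb G$ is abelian if $b_1=4$, is $\mathfrak{heis}\oplus\mathbb R$ if $b_1=3$, and is filiform if $b_1=2$. **We assume (N) throughout §§5–7.**

## 5. Cylinders with at most one handle

Fix $\phi$ and take $B$ from Proposition 4.1, replacing $X$ by $X_n$. Choose $J$ to be a product near the tori. Then $B$ has a Thom form $\nu$ that is nonnegative on complex lines, and

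$$\omega=\nu+\sum_j\eta_j+d\vartheta,\qquad\eta_0=d\theta\wedge\lambda,\tag{5.1}$$

with $\vartheta$ periodic. From $B^2=0$ we get $\lambda(\Gamma)=v$. After a further finite cover and rescaling, we can arrange that

$$\Gamma\in\Lambda,\qquad\lambda(\Lambda)=v\mathbb Z.\tag{5.2}$$

Indeed, by (N), $\Lambda$ is the lattice of invariants in $H=H_1(Q\cap\ker\phi)/\text{torsion}$, and the same holds in every cover. Scale so that $\Gamma$ is primitive, and take the cover given by $\mathbb Z\Gamma+mH$. Its lattice is $\mathbb Z\Gamma+m\Lambda$, which satisfies (5.2) for suitable $m$. A further cyclic cover makes $\Gamma$ the slice of an integral class, so §3 applies. In this section $N=\pi_1X_\infty$.

Write $\nu(C)=\int_C\nu$. Integrate (5.1) over a curve $C$ of slice $\Gamma$, with weight $w=e^{-\delta|h-s|}$ for a small fixed $\delta$. Absorbing the error terms gives

$$\int_Cw\,\omega\le c\Big(1+\int_Cw\,\nu\Big),\tag{5.3}$$

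provided the left side is finite. Call $C\in\mathcal Z$ *bounded* if $\nu(C)<\infty$ and its areas in slabs are bounded.

**Lemma 5.1.** *A bounded curve is $C_0+Z$, where $C_0$ is irreducible, of multiplicity one, with exactly two ends, and $Z$ is compact. Every component of $Z$ meets $C_0$.*

*Proof.* Take a noncompact irreducible component of $C\cap\{h\geq s\}$. It has slices of bounded length in every distant slab. Translating them back shows that its integral slice class $\gamma$ is periodic. So $\lambda(\gamma)\in v\mathbb Z$ by (5.2).

If $\lambda(\gamma)\le0$, then (5.1) and Stokes' theorem give this component finite area, contradicting monotonicity. The values $\lambda(\gamma)$, with multiplicities, add up to $v$. So there is exactly one such component, of multiplicity one. The same holds at $-\infty$. Both ends belong to one irreducible curve, since $\Gamma\neq0$.

For a compact component $Z'$, the number $C_0\cdot Z'=\omega(Z')=\nu(Z')$ is a positive integer. So there are finitely many, and each meets $C_0$. ∎

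Define $g(C)$ as the sum of the geometric genus of $C_0$, the total delta invariant of $C_0$, and $C_0\cdot Z$.

We need a semicontinuous substitute for $g$ on all of $\mathcal Z$. Let $V$ be a compact domain such that $C$ is smooth, transverse and of multiplicity one along $\partial V$. The trivialization of the canonical bundle and the boundary tangents give a normal framing of $C\cap\partial V$. Let $e(C,V)$ be the relative self-intersection of $C\cap V$, minus the number $n_0$ of boundary circles that are null-homotopic in $X$. This is locally constant in $C$.

Write $C\cap V=C_1+C_2$, where $C_2$ consists of the closed components. Adjunction gives

$$e(C,V)=-\chi(\widehat C_1)+2\delta(C_1)+2C_1\cdot C_2-n_0,\tag{5.4}$$

where $\widehat C_1$ is the normalization. The function $e(C)=\sup_Ve(C,V)\geq0$ is lower semicontinuous.

For bounded $C$ we have $e(C)\geq2g(C)$. To see this, take $V$ to be a neighbourhood of the component of $C\cap\{|h|\le s\}$ that contains the zero level, for large generic $s$. This component has a homologically nontrivial boundary circle on each side.

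Define

$$\mathcal K=\{C\text{ bounded}:\ \nu(C)\le3,\ e(C)\le3\}.$$

It is compact by (5.3), and $g\le1$ on it.

**Proposition 5.2.** *$\mathcal K$ is not negligible.*

*Proof.* Suppose it is, and take the measures of Proposition 3.2(b). By (5.1), the mean of $\int\nu$ over a period is at most $1$. By (5.3), the mean area of each slab is bounded independently of $L$.

Let $e_s$ be the supremum of $e(C,V)$ over $V\subset\{|h|<s\}$. For $L\gg s$, close up at a level away from the $\tau^L$-translates of this window. Let $D$ be a resulting closed curve, and choose a domain $V_i$ in each of its windows. Write $D=D_1+D_2$, where $D_1$ consists of the components meeting some $\partial V_i$. Since $D_2^2\geq0$,

$$D^2\geq-\chi(\widehat D_1)+2\delta(D_1)+2D_1\cdot D_2\geq\sum_ie(D,V_i).$$

The last inequality holds because the only pieces of $\widehat D_1$ outside the $V_i$ with positive Euler characteristic are discs, and the terms $n_0$ account for them. Applying (4.1) to each ergodic component shows that the mean of $e_s$ is at most $2$.

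Let $L\to\infty$. A limit measure vanishes on $\mathcal O$, and under it $\nu(C)$ has mean at most $1$ and $e(C)$ has mean at most $2$. Almost every curve is bounded, by (5.3). Markov's inequality gives $\mathcal K$ measure at least $1-\frac13-\frac12>0$. This contradicts $\mathcal K\subset\mathcal O$. ∎

Write $\mathcal K=\mathcal K_0\sqcup\mathcal K_1$ according to the value of $g$. Curves in $\mathcal K_0$ are embedded cylinders. A curve in $\mathcal K_1$ is reduced and connected. It consists of two embedded annular ends and a compact *core* with two boundary circles.

Such a curve determines a *triple* $(S,[b_-],[b_+])$, up to conjugacy in $N$. Here $S$ is the image of its fundamental group, and $[b_\pm]$ are the $S$-conjugacy classes of its end circles, oriented as slices. The group $S$ is finitely generated.

**Lemma 5.3.** *The set $\mathcal K_1$ is open in $\mathcal K$, and the $N$-conjugacy class of the triple is locally constant on it. Cores can be chosen of uniformly bounded height, and $\tau$ acts properly and cocompactly on $\mathcal K_1$.*

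*Proof.* Any compact part of $C\in\mathcal K$ lies in a connected subcurve $P$ with two essential boundary circles. Let $V$ be a regular neighbourhood of $P$. For nearby $C'\in\mathcal K$, the curve $P'=C'\cap V$ has two boundary circles. It is connected, since neither circle is null-homologous and compact components meet the main component. By (5.4) it has the same arithmetic genus as $P$.

Near a singular point of $P$, the boundary circles of $P'$ in a small ball link positively, so they are joined within that ball. Hence $\pi_1P'\to\pi_1V=\pi_1P$ is onto. If $P$ is a core, then so is $P'$. This proves the first sentence.

By compactness and translation invariance, the part of any $C\in\mathcal K$ in a region of bounded height lies in such a subcurve of uniformly bounded height. Subdividing loops, we see that $H_1(C)$ is generated by loops of uniformly bounded height. So a curve in $\mathcal K_1$ has either a singular point or two such loops with nonzero intersection number. This gives a core of bounded height.

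Curves whose core meets a fixed slab cannot converge to a cylinder, by the first paragraph. They therefore form a relatively compact subset of $\mathcal K_1$. ∎

In particular there are only finitely many triples up to conjugacy in $\pi$. Call a triple *mobile* if it is fixed by some $t\in\pi$ with $\phi(t)\ne0$. By Lemma 5.3, the curves realizing one $N$-conjugacy class of non-mobile triples form a compact open subset of $\mathcal K$.

Let $\mathcal B\subset N$ be the set of elements represented by end circles of curves in $\mathcal K$. It is invariant under conjugation by $\pi$, and each element has homology class $\Gamma$. Each $b\in\mathcal B$ commutes with an element on which $\phi\neq0$. This is because its end contains essential circles of bounded length at arbitrarily distant heights, and two of these are homotopic to translates of each other.

Let $\sim$ be the equivalence relation on $\mathcal B$ generated by identifying all elements of $[b_-]\cup[b_+]$, for every mobile triple.

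**Theorem 5.4.** *Some equivalence class has finite orbit under conjugation by $N$.*

*Proof.* Suppose not. Let $\widehat X\to X_\infty$ be the covering whose fibre is the $N$-set $\mathcal B/{\sim}$. All its components have infinite degree.

For $p\in C$, travel in $C$ from $p$ to an end circle, go around it, and return. If $C$ is a cylinder or has a mobile triple, this defines a point $\ell(C,p)\in\widehat X$, independent of choices. If the triple is not mobile and $p$ lies outside the core, use the annular end containing $p$. The proof of Lemma 5.3 shows that $\ell$ is continuous away from the non-mobile cores.

Let $\mathcal I_s$ be the union of those non-mobile classes that contain a curve whose core meets $\{|h|\le s+1\}$. It is compact and open. For $\mathcal P=\mathcal K\setminus\mathcal I_s$, the lift $\ell$ is defined over $R=\{|h|\le s\}$.

Fix $x_0$ at height zero. The values of $\ell$ over $x_0$ form a finite set, which decreases as $s$ grows. For large $s$, each of these values is therefore joined, over $R$, to a lift of $x_0$ outside that set. This is condition 3 of Definition 3.1 for $\mathcal P$.

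A distant translate of $\mathcal I_s$ lies in $\mathcal P$. So $\mathcal I_s$ satisfies condition 3 for the corresponding translates of $R$ and $x_0$. Both sets are open and closed, so conditions 1 and 2 hold with $x$ locally constant. Thus $\mathcal K$ is negligible, contradicting Proposition 5.2. ∎

Theorem 5.4 is available for every rational $\phi\neq0$ and every rational symplectic class near $[\omega]$. In each case it applies to a finite-index subgroup of $\pi$, which contains $K$.

## 6. A finitely generated kernel

**Proposition 6.1.** *There is a nonzero rational character of $\pi$ whose kernel is finitely generated and contains $\mathbb Z^2$.*

The statement is unaffected by passing to finite-index subgroups. For any rational $\phi_0\neq0$, §5 provides a subgroup $A=\langle b_0,t_0\rangle\cong\mathbb Z^2$. Here $b_0$ represents a multiple of the slice class for $\phi_0$, and $\phi_0(t_0)\neq0$.

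### 6.1. Proof when $b_1\geq3$

The skew form $\omega(\cdot,\cdot)$ on $H^1$ is nondegenerate if $b_1=4$. If $b_1=3$ it has rank two, because products of one-dimensional classes span a Lagrangian subspace of $H^2$. In that case take $\phi_0$ in its radical. In both cases

$$A^\perp=\{\chi:\ \omega(\phi_0,\chi)=0,\ \chi(t_0)=0\}$$

is a plane on which the form is nonzero.

Apply §5 to a rational $\phi\in A^\perp$. For a mobile triple, the restriction of $\phi$ to $\langle S,t\rangle$ has kernel $S$, so it is axial. There are finitely many triples up to conjugacy. So we can choose a rational $\chi\in A^\perp$ near $\phi$ that is axial on all these groups and has $\omega(\phi,\chi)\ne0$.

Consider a tree action with length function $|\chi|$. Every $b\in\mathcal B$ is hyperbolic. Each $\langle S,t\rangle$ preserves a line, so equivalent elements have the same axis. By Theorem 5.4, a finite-index subgroup of $\ker\phi$ preserves the axis of some $b$. This subgroup contains a power of every conjugate of $b$, so the axis is invariant under the whole group. Thus $\chi$ is axial, and (G1) applies. ∎

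### 6.2. Proof when $b_1=2$

The Lie algebra has relations $[e_1,e_2]=e_3$ and $[e_1,e_3]=e_4$. Put $\psi=e^1$, scaled to be primitive, and take $\phi_0=\psi$. Then $b_0$ is rationally null-homologous in $X$, so some $\phi$ independent of $\psi$ vanishes on $A$. Change basis so that $\phi=e^2$. Apply §5 to $\phi$, and let $N=\ker\phi$. We show that $N$ is finitely generated.

An element $b\in N$ of class $\Gamma$ maps to $\exp(ce_3+ue_4)\in\mathbb G$, with $c\ne0$ fixed. Define its *position* as $p(b)=u/c$. Then

$$p(\gamma b\gamma^{-1})=p(b)+\psi(\gamma).\tag{6.1}$$

In particular the centralizer of $b$ lies in $\ker\psi$. Also, a loop of bounded length representing $b$ lies where the $\psi$-coordinate is $p(b)+O(1)$.

**Lemma 6.2.** *If $G\subset\ker\psi$ is finitely generated, then a finite-index subgroup of $G\cap N$ lies in a finitely generated subgroup of $N$.*

*Proof.* Pass to the $m$-fold cover defined by $\psi$, with $m$ large. The lattice $\Lambda$ has rank one and its generator lifts. So §5 applies to this cover, with the pulled-back data rescaled. Let $\mathcal K$ be its space of curves. The position of a free loop now lies in $\mathbb R/m\mathbb Z$.

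*Cylinders are thin.* We claim that each $C\in\mathcal K_0$ stays within $O(1)$ of its position, uniformly in $m$. Project $C$ to the original $X_\infty$. By (5.3), both ends contain distant essential circles of uniformly bounded length.

The group $H^2(M)$ is spanned by $e^{14}$ and $e^{23}$. The class $[\nu]$ is isotropic and not in $\mathcal F=\langle e^{23}\rangle$, so it is a multiple of $e^{14}$. This form vanishes on the cosets of the abelian subgroup $\ker\psi\subset\mathbb G$. It therefore has a primitive that is invariant under this subgroup and uniformly bounded near $\psi=p(b)$. Stokes' theorem between the two circles gives $\nu(C)=O(1)$.

By (5.3), every slab now contains an essential circle of uniformly bounded length. The annuli between successive circles have bounded area by (5.1), and hence bounded diameter. This proves the claim.

*A lift.* Fix a closed connected surface $F$ in the infinite cyclic cover, with $\omega(F)\ne0$. Write $N_m$ for the fundamental group of that cover. Lift $C\in\mathcal K_1$ to the cover with group $S$. Its intersection numbers with the components of the preimage of $F$ form a finitely supported function $z$ on $S\backslash N_m/\pi_1F$. This function is nonzero and locally constant in $C$.

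The pairs $(S,z)$ form an $N_m$-set. The curves of $\mathcal K_1$ lift continuously to the associated covering. The stabilizer of a pair virtually fixes a double coset, so it lies virtually in a finitely generated group $\langle S,\gamma\,\pi_1F\,\gamma^{-1}\rangle$. If the lemma fails, then every conjugate of $G\cap N$ has only infinite orbits on this set. We show that $\mathcal K$ is then negligible.

*The base point.* Position is locally constant on $\mathcal K_0$. The two end positions $p_\pm$ divide $\mathcal K_1$ into finitely many open and closed sets $\mathcal Q$. Fix a loop that goes once around the $\psi$-circle. For each $\mathcal Q$, choose $x_{\mathcal Q}$ on this loop at $\psi$-distance at least $m/5$ from both $p_-$ and $p_+$.

A conjugate of $G\cap N$ is carried by a connected graph based at $x_{\mathcal Q}$ whose $\psi$-width is independent of $m$: lift a bouquet of generators of $G$. Let $R$ be a finite connected subgraph. By thinness, curves of $\mathcal Q$ that meet $R$ cannot converge to a cylinder. So they form a compact set $\mathcal P$. The lift takes finitely many values over $x_{\mathcal Q}$, and all orbits are infinite. Hence condition 3 holds for large $R$.

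On $\mathcal K_0$, let $x(C)$ be the point of the loop opposite the position of $C$. On a large compact part of $\mathcal Q$, let $x=x_{\mathcal Q}$. Outside this part the core is very high or very low, and the curve meets the loop only near $p_-$ or only near $p_+$. There we move $x$ along the loop to the opposite point, avoiding that position. This gives conditions 1 and 2, and contradicts Proposition 5.2. ∎

Now consider a tree action with length function $|\phi|$. Finitely generated subgroups of $N$ fix points. Let $t,t'$ be hyperbolic elements centralizing $b\in\mathcal B$. By (6.1) and Lemma 6.2, the normal subgroup $\langle t,t'\rangle\cap N$ of $\langle t,t'\rangle$ fixes a point. The quotient is cyclic, so $t$ and $t'$ have the same axis. Call it $L(b)$.

For a mobile triple, $S$ fixes the axis of $t$ pointwise, and each element of $[b_\pm]$ commutes with an element of $St$. Hence $L(b)$ depends only on the equivalence class of $b$. By Theorem 5.4, a finite-index subgroup of $N$ preserves a line. All its elements are elliptic, so it fixes a point, and therefore so does $N$. Since $\pi/N$ is cyclic, $\pi$ preserves a line. So $\phi$ is axial and $N$ is finitely generated. ∎

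## 7. The end of case (N)

From now on let $N=\ker\chi$ be the kernel from Proposition 6.1. By (G2) it is the group of an orientable $PD_3$-space.

A characteristic finite-index subgroup of $N$ is the intersection of $N$ with a finite-index subgroup of $\pi$. So every finite-index subgroup of $N$ contains $K$. Thus all finite quotients of $N$ are nilpotent. Moreover $N$ is torsion-free, since it is virtually torsion-free and all torsion lies in $K$.

**Lemma 7.1.** *$N$ has one end, so $X$ is aspherical.*

*Proof.* Otherwise take a Grushko decomposition $N=P_0*\cdots*P_k$ with $k\geq1$. Some factor, say $P_0$, maps nontrivially to $Q$. The others have no nontrivial finite quotients, since otherwise $N$ would have a non-nilpotent finite quotient. They therefore lie in $K$, and $P_0$ maps onto $N/K$. No factor is cyclic, so $\pi$ permutes their conjugacy classes.

By the Kurosh theorem, $K$ is the free product of $K\cap P_0$ and conjugates of $P_1,\dots,P_k$. The group $Q$ permutes the $K$-conjugacy classes of the latter factors, and $N/K$ acts freely on them. Let $I$ be one $Q$-orbit; its stabilizers are cyclic. Killing the other factors and making these ones commute gives a quotient $\bar\pi$ of $\pi$, with

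$$1\to P=\bigoplus_{i\in I}P_{(i)}\to\bar\pi\to Q\to1.$$

Choose a rational $\phi\ne0$ that kills the stabilizers and has $\omega(\phi,\chi)=0$. This is possible because either $b_1\geq3$, or $b_1=2$ and the skew form vanishes. Apply §5 to $\phi$. Each $b\in\mathcal B$ lies in $N$ and has nontrivial image in $Q$. So its orbits on $I$ are infinite, and its centralizer in $\bar\pi$ embeds in $Q$.

The character $\phi$ defines a height function on $I$. For a mobile triple, $\bar S\cap P$ is normally generated in $\bar S$ by a finite set, because the quotient is finitely presented. Since $S$ preserves heights, the support of $\bar S\cap P$ has bounded height. It is invariant under $t$, so it is empty. Thus $\bar S$ embeds in $Q$.

Any two elements of $\mathcal B$ commute in $Q$: they are rationally homologous in $Q\cap\ker\phi$, which is nilpotent of class at most two. So elements identified by one mobile triple commute in $\bar\pi$. Their centralizers embed in $Q$, so commutation in $\bar\pi$ is transitive on $\mathcal B$. Hence all equivalent elements commute in $\bar\pi$.

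By Theorem 5.4, some $\gamma\in K$ with nontrivial image in the infinite group $P$ preserves the class of some $b$. Then $\gamma b\gamma^{-1}$ centralizes $b$ in $\bar\pi$ and has the same image in $Q$, so the two are equal in $\bar\pi$. Thus a nontrivial element of $P$ centralizes $b$, a contradiction. ∎

If $N$ is virtually polycyclic or a Seifert manifold group, it is residually finite. Then $K=1$ and $(*)$ holds. Suppose neither is the case.

By (G3), the action of $N$ on its JSJ tree extends to $\pi$. Subdivide to remove inversions, and collapse all but one orbit of edges. We obtain a minimal $\pi$-tree $\mathcal T$ whose edge group $\Delta$ is polycyclic of Hirsch length three. Nontrivial elliptic elements of $N$ still have bounded fixed sets.

The image of $\Delta$ spans a proper subalgebra $\mathfrak d$ of the Lie algebra of $\mathbb G$. So the space $V$ of rational characters vanishing on $\Delta$ is nonzero. We record three facts for $0\ne\phi\in V$.

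**(i) No finite-index subgroup of $\ker\phi$ preserves a point or a line.** Otherwise, by normality, either $\ker\phi$ acts trivially or $\mathcal T$ is a line. In both cases a nontrivial element of $N$ fixes all of $\mathcal T$.

**(ii) For a mobile triple, $S$ fixes a point.** Otherwise its minimal subtree is $t$-invariant and has finitely many $S$-orbits of edges. Then some $st^j$ with $j\neq0$ fixes an edge, although $\phi(st^j)\neq0$.

**(iii) Some $b\in\mathcal B$ has unbounded fixed set.** Suppose not. Assign to $b$ its axis if it is hyperbolic, and the centre of its fixed set otherwise. For a mobile triple, the fixed set of $S$ is bounded, so $\langle S,t\rangle$ fixes its centre $o$. Each $b\in[b_\pm]$ commutes with some $st$. This element fixes no edge, so $o$ is its only fixed point, and $b$ is assigned $o$. The assignment is thus constant on equivalence classes, and Theorem 5.4 contradicts (i).

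If $\dim V\geq2$ or $b_1=2$, we can choose $\phi\in V$ with $\omega(\phi,\chi)=0$. Then $\mathcal B\subset N\setminus\{1\}$, contradicting (iii). So $V=\langle\phi\rangle$ and $b_1\geq3$. As $[\omega]$ varies, $\Gamma$ ranges over an open set in a space of dimension $b_1-1\geq2$. Two cases remain.

*Suppose $\dim\mathfrak d=2$.* Then $b_1=3$, and $\mathfrak d$ injects into the abelianization. So $\ker\phi\subset\mathbb G$ is abelian, and $\mathfrak d$ does not contain the two-dimensional centre of the Lie algebra. The images of elements of $\mathcal B$ are central and determined by $\Gamma$. For generic $[\omega]$ they avoid all conjugates of $\exp\mathfrak d$. Then no $b$ fixes an edge, contradicting (iii).

*Suppose $\dim\mathfrak d=3$.* The class $[\Delta]\in H_3(X;\mathbb Q)$ is then dual to a nonzero multiple of $\phi$, as one sees in $M$. The vertex groups have infinite index, so the Mayer–Vietoris map $H_4(\pi;\mathbb Q)\to H_3(\Delta;\mathbb Q)$ is an isomorphism. An amalgam would force $[\Delta]=0$ in $X$. So the splitting is an HNN extension, and its stable-letter character is proportional to $\phi$.

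In a mobile triple, $t$ is therefore hyperbolic. By (ii), $S$ fixes its axis. Hence $S\cap N=1$, the group $S$ is cyclic, and $b_-=b_+$. The relation $\sim$ is thus trivial. Theorem 5.4 gives an element $b$ whose centralizer has finite index in $\ker\phi$.

Varying $[\omega]$ gives a second such element $b'$, independent of $b$ in $H_1(\ker\phi;\mathbb Q)$. Some nontrivial product $b^ib'^j$ lies in $N$. Its axis, or the centre of its fixed set, is preserved by a finite-index subgroup of $\ker\phi$. This contradicts (i), and proves $(*)$ in case (N). ∎

## 8. Case (L)

Here $b^+=1$, and we can use closed curves. Let $\phi,\psi$ be a basis of $H^1(X;\mathbb Z)$, ordered so that the nonzero isotropic class $F=\phi\cup\psi$ has positive area. Taubes's theorem and the wall-crossing formula [Ta, LL1, LL2] give

$$\operatorname{Gr}(A)=\pm A\cdot F\qquad\text{if }A^2\geq0\text{ and }\omega(A)>0.\tag{8.1}$$

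Let $B$ be a primitive class of positive area on the other isotropic line. All curves lie in the cone spanned by $B$ and $F$, so (8.1) represents $B$ by a single embedded symplectic torus. Pass to the cover given by its image in $\mathbb Z^2$; then $B\cdot F=1$.

Choose $J$ and a nonnegative Thom form $\nu$ for $B$ as before. Let $h=(h_1,h_2):\widetilde X\to\mathbb R^2$ be an equivariant map on the $\mathbb Z^2$-cover. Then

$$\omega=a\nu+a'dh_1\wedge dh_2+d\vartheta,\qquad a,a'>0.\tag{8.2}$$

On $X_{n,n}=\widetilde X/n\mathbb Z^2$, let $B_n$ be the preimage of $B$, let $F_n$ be the fibre class, and put $A=B_n+F_n$. Every curve in class $A$ is reduced and connected, of arithmetic genus two.

Take a generic structure $J_n$ sufficiently close to $J$, with $J_n\to J$. By transversality and gluing [Si], the curves in class $A$ form a closed oriented surface $\mathcal M$. Finitely many have one node, and the others are embedded. The universal curve $\mathcal C\subset\mathcal M\times X_{n,n}$ is a closed oriented four-manifold. By (8.1) it maps to $X_{n,n}$ with degree $\pm1$. Replace $\mathcal M$ by a component for which the degree $d$ is nonzero.

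**Lemma 8.1.** *For each $R$ there is $R'$ such that the following holds for large $n$. The part of any $C\in\mathcal M$ over a disc of radius $R$ lies in a connected subcurve with one boundary circle, lying over the concentric disc of radius $R'$.*

*Proof.* Each $C$ has degree one over $\mathbb R^2/n\mathbb Z^2$, and $\nu(C)=1$. Integrating (8.2) with an exponential weight bounds its local area uniformly in $n$.

Let $D\subset\widetilde X$ be a limit of translates of such curves, as $n\to\infty$. As in Lemma 5.1, an end of $D$ with nonpositive degree over $\mathbb R^2$ would have finite area. So $D$ has one end, of multiplicity one. Its compact part has class $0$ or $F$, because $\nu(D)\le1$, and it meets the noncompact component. Thus $D$ is reduced and connected.

By (5.4) and the linking argument of Lemma 5.3, its arithmetic genus is at most two. Hence any compact part of $D$ lies in a connected subcurve with one boundary circle. Nearby curves contain corresponding subcurves. Compactness gives the uniform statement. ∎

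Call these subcurves *bounded pieces*. For smooth $C$, the kernel of $H_1(C)\to\mathbb Z^2$ is a symplectic lattice of rank two. So a bounded piece has genus at most one, and any two bounded pieces of genus one meet. They then lie in a larger bounded piece and are isotopic.

Such a piece exists. Choose points of $C$ over a unit grid, and join neighbours by bounded paths using Lemma 8.1. Subdividing loops shows that the kernel above is generated by bounded loops. Two of them have nonzero intersection number, and they lie in a bounded piece of genus one. Near a nodal curve, a bounded piece containing the vanishing cycle also has genus one, since that cycle is essential.

For large $n$, the family therefore splits along a circle bundle into two parts. The *inner* part is a family of one-holed tori that map trivially to $\mathbb Z^2$, and it contains all the nodes. The *outer* part is a bundle of one-holed tori with homologically trivial monodromy. On the inner part, $h$ factors up to homotopy through a map $\sigma:\mathcal M\to T^2$.

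We claim that $\deg\sigma\ne0$. Let $\epsilon$ be the vertical Euler class of $\mathcal C$. Capping the outer part gives a trivial torus bundle. So $\epsilon$ is supported in the inner part, with fibre degree $-2$, and

$$\int_{\mathcal C}\epsilon\cup F_n=-2\deg\sigma.$$

On the other hand, adjunction gives $\epsilon=-[\mathcal C]|_{\mathcal C}$. The product of $F_n$ with any class in $H^1(X_{n,n})$ vanishes. So the Künneth decomposition gives

$$\int_{\mathcal M\times X_{n,n}}[\mathcal C]^2\cup F_n=2d\,(A\cdot F_n)=2d.$$

Thus $\deg\sigma=d\neq0$.

The image $\pi'$ of $\pi_1\mathcal C$ has finite index in $\pi$. It is generated by the images $S$ and $S'$ of the inner and outer fibre groups, together with elements $t_i$ lifting loops in $\mathcal M$. The outer monodromy is freely isotopic to the identity. So we may choose each $t_i$ to centralize $S'$ and normalize $S$. The images in $\mathbb Z^2$ of $S'$ and of $\langle t_i\rangle$ both have rank two.

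Let $\chi$ be a nonzero real character of $\mathbb Z^2$, and let $\pi'$ act on a tree with length function $|\chi|$. Some element of $S'$ is hyperbolic, with axis $L$, and all $t_i$ preserve $L$. Some $t_i$ is hyperbolic, so it has axis $L$, and then $S'$ preserves $L$. The restriction of $\chi$ to $\langle S,t_i\rangle$ has finitely generated kernel $S$, so $S$ preserves $L$ too. Thus every $\chi$ is axial.

By (G1), $\pi_1\widetilde X$ is finitely generated. Applying (G2) twice, $\widetilde X$ is homotopy equivalent to a closed orientable surface, of genus $g$ say.

*Suppose $g\geq2$.* After first passing to a finite cover, we may assume $g\geq3$. Then $X_{n,n}$ is homotopy equivalent to a genus $g$ bundle over $T^2$. Its vertical Euler class satisfies the Milnor–Wood inequality. So it vanishes on the torus $B_n$, and has absolute value at most $2$ on the genus two class $B_n+F_n$. This gives $2g-2\le2$, a contradiction.

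*Suppose $g=0$.* Then $X$ is spin, with fundamental group $\mathbb Z^2$ and Euler characteristic zero. So it is homeomorphic to $S^2\times T^2$ [Hi, Ch. 6]. By [Bar, Theorems 1.1 and 1.4], the mod 2 Seiberg–Witten invariants of all spin structures vanish on $S^2\times T^2$, and on every smooth manifold homeomorphic to it. But the canonical spin$^c$ structure of $X$ is spin and has invariant $\pm1$ [Ta], a contradiction.

Hence $g=1$. So $(*)$ holds in case (L) as well, and the Theorem is proved. ∎
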